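# Infinite loops on every supercritical Galton–Watson tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random interchange process has infinite cycles at all large times on almost every infinite supercritical Galton–Watson tree. The offspring law is arbitrary: the mean may be close to one, and leaves and heavy tails are allowed. The result persists in the random loop model with a small proportion of bars. For Poisson offspring with mean $m\downarrow1$, the loop threshold lies between two negative powers of $m-1$, so it is exponentially large in the threshold of link percolation. We also obtain macroscopic cycles on every supercritical Erdős–Rényi graph at every sufficiently large time.

## 1 Introduction

In the random interchange process, each edge of a graph exchanges the particles at its endpoints at rate one. At time $\beta$ this gives a random permutation of the vertices. Tóth [15] used its cycles to represent the quantum Heisenberg ferromagnet, and Ueltschi [16] placed it in a family of random loop models with two kinds of links, crosses and bars.

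The basic question is whether infinite cycles appear once $\beta$ is large. Elboim and Sly [4] proved that they do on $\mathbb Z^d$ for $d\ge5$. Spontaneous magnetisation of the ferromagnet itself, for $d\ge3$, is proved in the recent preprint [12].

An infinite loop needs an infinite cluster of edges carrying links. On the complete graph the two phenomena begin together [14], whereas on graphs of bounded degree loops begin strictly later [11]. Klippel, Lees and Mönch made this comparison for Galton–Watson trees. They proved strict inequality of the thresholds when the mean is finite [8], and showed that both interchange thresholds vanish when it is infinite [9].

Their strict inequality leaves open whether the loop threshold is finite at all. The known existence results require strong branching. Angel [1], Hammond and Hegde [6], and Betz, Ehlert, Lees and Roth [3] treat regular trees. Hammond [5] treats trees of bounded degree in which every vertex has at least two children. Betz, Ehlert and Lees [2] treat Galton–Watson trees under conditions that require a large mean.

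A general supercritical tree has arbitrarily long unbranched stretches, large finite bushes and unbounded degrees. Loops are not monotone in the graph, so one cannot simply discard these parts. We prove three results.

*Every supercritical Galton–Watson tree has infinite cycles at all large times.*

*Near criticality, for Poisson offspring, the loop threshold is exponentially large in the link threshold.*

*Every supercritical Erdős–Rényi graph has macroscopic cycles at all large times.*

These are Theorems A, B and C. For the last, the closest work is that of Poudevigne [13] on random regular graphs and of Klippel [7]. For the interchange process on Erdős–Rényi graphs, [7] requires mean degree larger than four and averages over $\beta$.

The proof of Theorem A rests on an inequality for escape probabilities that holds on every tree. During its first period, a loop is a random walk. To close later, it must pass back through the vertices where that walk left a subtree untouched. Each such passage offers a new attempt to escape, whatever has happened in between.

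The idea that a returning loop must overcome a sequence of obstacles comes from Hammond's "useful bars" [5]. Here the obstacles enter a recursion in which only their expected number matters. This is what allows arbitrarily weak branching. Theorem B also uses a deterministic estimate in the opposite direction: finite bushes join outgoing strands to returning ones.

The natural deterministic version of Theorem A is the following.

**Problem.** *Does the interchange process have infinite cycles for large $\beta$ on every tree with branching number greater than one?*

We do not settle this problem. Our method needs the random walk to find escape routes within a single period, and a general tree need not provide them.

**Outline of the remaining sections.** Section 2 defines the model and states the main theorems. Section 3 couples a loop to a random walk and proves the escape inequality. Section 4 solves this inequality on Galton–Watson trees. Section 5 proves the cutting criterion behind the lower bound in Theorem B. Section 6 proves Theorems A, B and C.

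## 2 Model and main results

Fix $\beta>0$ and $u\in[0,1]$. Each edge of a locally finite graph carries an independent Poisson process of *links*, of rate one, on the circle $\mathbb R/\beta\mathbb Z$. Each link is independently a *cross* with probability $u$ and a *bar* otherwise. This is the model of [8] with time rescaled by $\beta$.

A *trajectory* moves at unit speed along the circle attached to its current vertex. On meeting a link it jumps across that edge. It keeps its time direction at a cross and reverses it at a bar. The trajectory through a point is its *loop*. It traverses no arc twice before closing. For $u=1$, loops correspond to cycles of the interchange permutation at time $\beta$.

As in [9], a loop is *infinite* if it visits infinitely many vertices. For a tree $T$ with root $o$, let $L_o$ be the loop through $(o,0)$, and put
$$
\vartheta_T(\beta,u)=\mathbb P_{T,\beta,u}(L_o\text{ is infinite}),\qquad
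\beta_c^{\mathrm{loop}}(T)=\inf\{\beta:\vartheta_T(\beta,u)>0\}.
$$
The edges carrying at least one link form Bernoulli percolation with parameter $1-e^{-\beta}$. Its threshold is denoted by $\beta_c^{\mathrm{link}}(T)$. On a Galton–Watson tree with mean $m\in(1,\infty)$, conditioned on survival, this threshold is almost surely $\log\frac m{m-1}$; see [10, Chapter 5].

**Theorem A.** *Let $T$ be a Galton–Watson tree with almost surely finite offspring and mean $m\in(1,\infty]$. There are $\beta_0<\infty$ and $u_0<1$, depending only on the offspring law, such that almost surely on survival*
$$
\vartheta_T(\beta,u)>0\qquad\text{for all }\beta\ge\beta_0\text{ and all }u\in[u_0,1].
$$
*Moreover, conditionally on survival, $\vartheta_T(\beta,1)\to1$ in probability as $\beta\to\infty$.*

Together with [8], this gives $0<\beta_c^{\mathrm{link}}<\beta_c^{\mathrm{loop}}<\infty$ for the interchange process whenever $1<m<\infty$. The next theorem shows how large the gap becomes.

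**Theorem B.** *There are $c,C\in(0,\infty)$ and $m_0>1$ with the following property. If $u=1$ and the offspring law is Poisson with mean $m\in(1,m_0)$, then almost surely on survival*
$$
c\,(m-1)^{-2/15}\le\beta_c^{\mathrm{loop}}(T)\le C\,(m-1)^{-16}.
$$
*In particular, $\log\beta_c^{\mathrm{loop}}(T)$ is of the same order as $\beta_c^{\mathrm{link}}(T)$ as $m\downarrow1$.*

The exponents are not optimal. We expect the true order to be $(m-1)^{-1}$.

**Theorem C.** *For every $m>1$ there are $\beta_1<\infty$ and $\rho>0$ with the following property. For all $\beta\ge\beta_1$ and $\varepsilon>0$ there is $\delta>0$ such that the interchange permutation at time $\beta$ on the Erdős–Rényi graph $G(n,m/n)$ satisfies*
$$
\liminf_{n\to\infty}\mathbb P\bigl(\text{at least }\rho n\text{ vertices lie in cycles of length at least }\delta n\bigr)\ge1-\varepsilon .
$$

For $m\le1$ all components have size $o(n)$, so the condition $m>1$ is necessary.

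## 3 Coupling to a random walk

Let $T$ be a locally finite rooted tree, with the children of each vertex ordered. Write $|x|$ for the generation of $x$ and $T_x$ for the subtree of descendants of $x$, including $x$.

For use in Theorem C, we allow some edges to be *irregular*. Such an edge carries an independent finite set of links whose law is invariant under rotations and reflections of the circle. All other edges are *regular* and carry the Poisson processes above. Theorems A and B use only regular edges.

Attach a parent $\bar o$ to the root. On the new edge put one link at time $0$, together with Poisson links of rate $\lambda\in\{0,1\}$. Start a trajectory at $(o,0)$ in the positive direction, and define
$$
q_k^\lambda(T)=\mathbb P(\text{the trajectory reaches generation }k\text{ before }\bar o),\qquad q_k=q_k^1 .
$$
These quantities decrease in $k$, and $q_0^\lambda=1$. By symmetry, the starting time and direction do not matter.

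A trajectory that stays in a finite part of $T$ must eventually reach $\bar o$, at the latest through the link at time $0$. A trajectory that never reaches $\bar o$ is unaffected by the new edge. Hence
$$
\vartheta_T\ge\lim_{k\to\infty}q_k^\lambda(T).\tag{1}
$$

We reveal the links as the trajectory moves. A pair $(e,t)$ is *explored* once the trajectory has occupied an endpoint of $e$ at time $t$. Every link found in this way is traversed.

At a stopping time of this exploration, the unexplored parts of the regular edges carry independent Poisson processes, conditionally on the past. This remains true if we also reveal finitely many arcs chosen on the basis of the past. Both statements are the usual independence property of Poisson processes; compare [1, 5, 6].

Let $X$ be the continuous-time walk from $o$ that crosses each regular edge at rate one and the new edge at rate $\lambda$. The trajectory has the law of $X$ until it meets a bar, arrives at a vertex incident to an irregular edge, or has run for time $\beta$. Indeed, until then it examines each time on the circle at most once.

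Fix integers $D\ge2$ and $N\ge1$. Let $v_1=o,v_2,\dots$ be the vertices of $T$ in the order of their first visits by $X$. We use the following notation.

- $S$ is the first time at which $X$ has visited $N+1$ vertices of $T$ or has reached $\bar o$.
- $J$ is the number of jumps of $X$ up to time $S$.
- $G$ is the event that no vertex visited up to time $S$ is incident to an irregular edge.

**Definition 3.1.** A vertex $b$ first visited before time $S$ is a *junction* if:

1. it has exactly $D$ children along regular edges;
2. within one time unit of its first arrival at $b$, the walk makes its next jump, and this jump is to the first of these children, $c(b)$;
3. the walk does not return to $b$ up to time $S$.

Let $y(b)$ be the second of these children, and let $\mathcal J$ be the set of junctions.

The subtrees $T_{y(b)}$ are disjoint and are unvisited at time $S$. Put
$$
a=\int_0^1e^{-(D+1)r}\,dr,\qquad c_D=\tfrac12e^{-3}a .
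$$

**Theorem 3.2 (Escape inequality).** *Let $\beta\ge4$, $0<\tau\le\beta$ and $k\ge1$. Then*
$$
q_k^\lambda(T)\ge
\mathbb E\Bigl[\mathbf 1_{G\cap\{S<\tau\}}\,u^J\Bigl(1-\prod_{b\in\mathcal J}\bigl(1-c_D\,q_{k-1}(T_{y(b)})\bigr)\Bigr)\Bigr],\tag{2}
$$
*where the expectation is over $X$.*

*Proof.* Couple the trajectory to $X$ and stop at time $S$. On $G\cap\{S<\tau\}$, the factor $u^J$ is the conditional probability that all links used so far are crosses. Fix such a history with $\mathcal J\ne\emptyset$, and write $q_b=q_{k-1}(T_{y(b)})$.

The current position lies in $T_{c(b)}$ for every junction $b$. To reach $\bar o$, the trajectory must therefore revisit all junctions, starting with the deepest. We bound the conditional probability that it reaches $\bar o$ before generation $k$.

*Step 1: clean junctions.* Split $\mathcal J$ according to the parity of the generation. One of the two classes, $\mathcal J'$, satisfies
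$$
\prod_{b\in\mathcal J'}(1-e^{-3}aq_b)
\le\prod_{b\in\mathcal J}(1-e^{-3}aq_b)^{1/2}
\le\prod_{b\in\mathcal J}(1-c_Dq_b).\tag{3}
$$
For $b\in\mathcal J'$, let $[s,s']$ be the time spent at $b$, so that $s'\le s+1$. Reveal the links of $\{b,c(b)\}$ in the arc $[s-1,s+2]$. Call $b$ *clean* if the only one is the cross at $s'$.

This cross is the only link previously found on that edge. Thus the junctions in $\mathcal J'$ are clean independently, each with probability at least $e^{-3}$. Because they have the same parity, the edge inspected for one of them is not incident to another.

*Step 2: the first return to a clean junction.* Let $b$ be clean, and suppose that the trajectory first returns to $b$ at time $t$ on the circle. It arrives from $c(b)$. The only part of the circle at $b$ that it has traversed is $[s,s']$. The only known links on edges at $b$ are those at $s$, $s'$ and $t$.

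We claim that the open arc of length one ahead of the trajectory is disjoint from $[s,s']$. If $t\ne s'$, then $t\notin[s-1,s+2]$, and the claim holds in either direction. If $t=s'$, the trajectory cannot retrace $[s,s']$, so it leaves $s'$ in the positive direction. The claim holds in this case too.

Along this arc there is no known link. The edge $\{b,y(b)\}$ is unexplored there, and each of the other $D$ edges at $b$ has links at conditional rate at most one. With conditional probability at least $a$, the next jump is therefore to $y(b)$.

*Step 3: the attempt to escape.* At this jump, nothing inside $T_{y(b)}$ has been explored. Apart from the entry link, the edge $\{b,y(b)\}$ carries Poisson links on its unexplored part and none elsewhere.

Add independent Poisson links on the explored part. This can only make the first return to $b$ earlier, and it does not change the trajectory before that return. After the addition we have exactly the experiment defining the numbers $q_j(T_{y(b)})$.

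Since $|y(b)|\ge1$, the trajectory reaches generation $k$ of $T$ before returning to $b$ with conditional probability at least $q_b$. The attempt made at the first return to $b$ thus succeeds with conditional probability at least $aq_b$.

*Step 4: conclusion.* If the trajectory reaches $\bar o$ before generation $k$, then the attempts at all clean junctions fail. Each failure is decided before the next attempt starts. Given the clean junctions, the probability that all fail is at most $\prod_{b\text{ clean}}(1-aq_b)$. Averaging over cleanliness and applying (3) proves (2). ∎

The proof uses no information about the trajectory between the attempts. In particular, it may wind around the time circle and interact with its past arbitrarily often.

## 4 Escape on Galton–Watson trees

Let $\zeta=(\zeta_j)$ be an offspring law with mean greater than one, and choose $D\ge2$ with $\zeta_D>0$. Let $\gamma$ be the probability, averaged over the Galton–Watson tree with $\bar o$ attached, that simple random walk from $o$ never visits $\bar o$. The following flow estimate is standard; compare [10].

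**Lemma 4.1.** *We have $\gamma>0$. If $\zeta$ is Poisson with mean $m>1$, then $\gamma\ge(1-1/m)^2$.*

*Proof.* For a fixed tree, the probability in question is the effective conductance from $\bar o$ to infinity. Truncating the offspring numbers decreases it. We may therefore assume that $\zeta$ has finite variance and mean $m>1$.

Let $W_x$ be the limit of the normalised generation sizes of $T_x$. Sending $m^{-|x|}W_x$ through the edge above each vertex $x$ defines a flow of strength $W_o$. Its energy is $\mathcal E=\sum_xm^{-2|x|}W_x^2$, and
$$
\mathbb EW_o=1,\qquad \mathbb E\mathcal E=\frac m{m-1}\,\mathbb EW_o^2<\infty .
$$
Thomson's principle and the Cauchy–Schwarz inequality give
$$
\gamma\ge\mathbb E[W_o^2/\mathcal E]\ge1/\mathbb E\mathcal E,
$$
where $0/0=0$. In the Poisson case, $\mathbb EW_o^2=m/(m-1)$. ∎

We allow a small perturbation of this tree. Each vertex has a $\zeta$-distributed number of children along regular edges. Independently, with probability at most $\eta$, it has finitely many further children along irregular edges, all with the same link law. Every child is the root of an independent copy of the whole construction. The case $\eta=0$ is the ordinary Galton–Watson tree.

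For a set $\mathcal P$ of parameter pairs $(\beta,u)$, put
$$
\hat q_k(T)=\inf_{(\beta,u)\in\mathcal P}q_k(T),\qquad \hat q(T)=\lim_{k\to\infty}\hat q_k(T).
$$
When $\eta>0$, we take $\mathcal P$ to be a single point.

**Proposition 4.2.** *Let $0<p\le\frac12\zeta_Da\gamma^2$, and set*
$$
N=\Bigl\lceil\frac2{c_Dp}\Bigr\rceil,\qquad \beta_0=\frac{3N^3}p .
$$
*There is $u_0<1$ such that, if $\eta\le p/(3(N+1))$ and $\mathcal P\subset[\beta_0,\infty)\times[u_0,1]$, then $\mathbb E\hat q(T)\ge p/2$.*

*Proof.* Take $\lambda=1$, and reveal the offspring of a vertex when $X$ first visits it.

For $j\le N$, the walk finds $v_j$ before $\bar o$ with probability at least $\gamma$. Given its history up to that arrival, conditions 1 and 2 of Definition 3.1 hold at $v_j$ with probability $\zeta_Da$. The walk then enters an unexamined subtree and never returns to $v_j$ with probability $\gamma$. Consequently
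$$
\mathbb E|\mathcal J|\ge N\zeta_Da\gamma^2\ge2Np.\tag{4}
$$

Next, suppose that the set of visited vertices has size $j$. The expected time spent at any one of them before leaving this set is at most the effective resistance to its complement. This resistance is at most $j$, by using the path to $\bar o$. The expected exit time is thus at most $j^2$, and
$$
\mathbb ES\le\sum_{j\le N}j^2\le N^3 .
$$
It follows that $\mathbb P(S\ge\beta_0)\le p/3$. Also $\mathbb P(G^c)\le(N+1)\eta\le p/3$. Since $J$ is almost surely finite, we can choose $u_0<1$ with $\mathbb E[1-u_0^J]\le p/3$.

The weight $w=\mathbf 1_{G\cap\{S<\beta_0\}}u_0^J$ then satisfies $\mathbb E[1-w]\le p$. As $|\mathcal J|\le N$, (4) gives
$$
\mathbb E\bigl[w|\mathcal J|\bigr]\ge Np.\tag{5}
$$

Apply (2) with $\tau=\beta_0$. Replace $u$ by $u_0$ and $q_{k-1}$ by $\hat q_{k-1}$ on the right, and take the infimum over $\mathcal P$ on the left. Given the walk up to time $S$ and the offspring of the visited vertices, the trees $T_{y(b)}$ are independent copies of $T$. Hence $\alpha_k=\mathbb E\hat q_k(T)$ satisfies
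$$
\alpha_k\ge\mathbb E\Bigl[w\bigl(1-(1-c_D\alpha_{k-1})^{|\mathcal J|}\bigr)\Bigr]
\ge p\bigl(1-(1-c_D\alpha_{k-1})^N\bigr).
$$
The second inequality uses (5) and the concavity of $j\mapsto1-(1-x)^j$ on $[0,N]$.

If $\alpha_{k-1}\ge p/2$, the choice of $N$ gives $\alpha_k\ge p(1-e^{-1})\ge p/2$. Since $\alpha_0=1$, induction and bounded convergence complete the proof. ∎

## 5 The cutting criterion

In this section $u=1$ and all edges are regular. For a vertex $x$ in generation $k$, let $o=x_0,x_1,\dots,x_k=x$ be its ancestral path. Fix an integer $h\ge1$.

Call $x_l$ a *reservoir* on this path if $l$ is even, $2\le l\le k-h$, the vertex $x_l$ has exactly one child $z$ other than $x_{l+1}$, and $T_z$ has exactly $h$ vertices. Let $R_h(x)$ be the number of reservoirs on the path.

**Theorem 5.1 (Cutting criterion).** *There is a universal $c>0$ such that, for every locally finite rooted tree, all $h,k\ge1$ and all $\beta\in[1,h]$,*
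$$
\mathbb P(L_o\text{ reaches generation }k)\le2\sum_{|x|=k}\exp\bigl(-c\,h^{-6}R_h(x)\bigr).
$$

A reservoir can hold a trajectory for any prescribed time up to a full period, at polynomial cost.

**Lemma 5.2.** *Let $B$ be a tree with $h$ vertices and root $z$. Start the rate-one walk at $z$, and let it leave $B$ from $z$ at rate one. The density $f$ of its exit time satisfies*
$$
f(r)\ge\tfrac12e^{-2}h^{-3}\qquad(0<r\le h).
$$

*Proof.* Let $-A$ be the generator of the killed walk. The matrix $A$ is symmetric and positive definite, and $A\mathbf 1=\delta_z$. Therefore
$$
f(r)=\langle\delta_z,e^{-rA}\delta_z\rangle=h\int\xi^2e^{-r\xi}\,\mu(d\xi),
$$
where $\mu$ is the spectral measure of $A$ for the unit vector $h^{-1/2}\mathbf 1$.

The entries of $A^{-1}$ are expected occupation times, and they are at most $h$. All eigenvalues of $A$ are thus at least $h^{-2}$. The mean of $\mu$ is $\langle\mathbf 1,A\mathbf 1\rangle/h=1/h$, so $\mu([h^{-2},2/h])\ge\frac12$. Restrict the integral to this interval. ∎

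*Proof of Theorem 5.1.* Delete all vertices beyond generation $k$. This does not change the event in question, and it leaves the bushes at all reservoirs intact. It suffices to bound the probability that $L_o$ visits a given $x$ in generation $k$ of this finite tree. Write $e_l=\{x_{l-1},x_l\}$.

*Step 1: counting strands.* Fix an even $i$. For $l>i$, let $K_l$ count the links on $e_{i+1}$ for which the trajectory leaving $x_i$ through that link reaches $x_l$ before returning to $x_i$. The sequence $K_l$ is non-increasing, and $\mathbb EK_{i+1}=\beta$.

These trajectories first arrive at $x_l$ through $K_l$ distinct links of $e_l$, which we call *entrances*. A link of $e_l$ is an *exit* if the trajectory leaving $x_l$ through it reaches $x_i$ before returning to $x_l$.

There are exactly $K_l$ exits. Indeed, trajectories pair the ways into the finite region between $x_i$ and $x_l$ bijectively with the ways out, and each boundary link supplies one of each.

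The entrances and exits are determined by the links on $e_{i+1},\dots,e_l$ and in the side branches at $x_{i+1},\dots,x_{l-1}$.

*Step 2: a reservoir removes a strand.* Let $x_l$ be a reservoir with $l\ge i+2$ and side child $z$. Put $d=1/(4h)$. The expected number of pairs of links on $e_l$ at cyclic distance less than $d$ is $\beta d\le\frac14$. With probability at least $\frac34$ there is no such pair, and this event is independent of the data determining $K_{l-1}$.

Suppose that there is no such pair and that $K_l\ge1$. Choose an entrance $s$ and an exit $t$. The forward distance $r$ from $s$ to $t$ lies in $[d,\beta]$, where $r=\beta$ if $s=t$. Consider the event that the trajectory from $(x_l,s)$ does the following:

1. it first jumps to $z$, after a time less than $d/2$;
2. it stays in $T_z$ until less than $d/2$ of the time $r$ remains;
3. it then returns to $x_l$ and stays there until it reaches $t$.

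It meets no link of $e_l$ during these two stays at $x_l$. All other relevant links are unexamined, and no time on the circle is used twice. By Lemma 5.2, the conditional probability of this event is
$$
\int_0^{d/2}\!\!\int_0^{d/2}e^{-2r_1}f(r-r_1-r_2)\,e^{-2r_2}\,dr_1\,dr_2\ge c'h^{-5},
$$
for a universal $c'>0$. On this event the chosen strand returns to $x_i$ without reaching $x_{l+1}$, so $K_{l+1}\le K_l-1$.

If $K_{l-1}\ge1$ and $K_l=0$, a decrease has already occurred. In all cases we obtain
$$
\mathbb EK_{l-1}-\mathbb EK_{l+1}\ge\tfrac34c'h^{-5}\,\mathbb P(K_{l-1}\ge1).\tag{6}
$$

*Step 3: independent stretches.* Let $M=\lceil8h^6/(3c')\rceil$. Suppose that $M$ reservoirs lie strictly between $x_i$ and $x_j$, where $i<j$ are even. Summing (6) over them gives
$$
M\cdot\tfrac34c'h^{-5}\,\mathbb P(K_j\ge1)\le\beta\le h .
$$
Thus $\mathbb P(K_j\ge1)\le\frac12$.

Divide the path at every $(M+1)$-st reservoir, starting with the first. A loop from $o$ to $x$ must cross each of the resulting stretches. The crossing events depend on disjoint sets of edges. Hence
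$$
\mathbb P(L_o\text{ visits }x)\le2\cdot2^{-R_h(x)/(M+1)} .
$$
Summing over $x$ proves the theorem. ∎

## 6 Proofs of the main theorems

*Proof of Theorem A.* Use Proposition 4.2 with $\eta=0$ and $\mathcal P=[\beta_0,\infty)\times[u_0,1]$.

Consider the property that $\hat q(T_x)=0$ for every vertex $x$. All finite trees have this property, and it passes to descendant subtrees. Its probability given survival is therefore zero or one [10, Proposition 5.6]. Proposition 4.2 excludes one. Thus, almost surely on survival, some $x$ has $\hat q(T_x)>0$.

Fix such a tree and any $(\beta,u)\in\mathcal P$. With positive probability, each edge of the path from $o$ to $x$ carries exactly one link, and the other edges at the strict ancestors of $x$ carry none. The trajectory from $(o,0)$ then enters $T_x$. It stays there forever with conditional probability at least $\hat q(T_x)$. This proves the first assertion.

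For the second, take $u=1$ and $\lambda=0$, and write $S_N$ and $\mathcal J_N$ to show the dependence on $N$. We now let $N$ vary, keeping $p$ and $\beta_0$ fixed. Averaging (2) as in Proposition 4.2 and using (1) gives, for $\beta\ge\beta_0$,
$$
\mathbb E\,\vartheta_T(\beta,1)\ge\mathbb E\Bigl[\mathbf 1_{\{S_N<\beta\}}\bigl(1-(1-c_Dp/2)^{|\mathcal J_N|}\bigr)\Bigr].\tag{7}
$$

Call a vertex a *permanent junction* if it satisfies conditions 1 and 2 of Definition 3.1 and the walk never returns to it. On survival, $X$ visits infinitely many vertices. At each first arrival at a vertex other than $o$, that vertex is a permanent junction with conditional probability $\zeta_Da\gamma>0$.

By Lévy's zero–one law, for each $j$ there is almost surely on survival a permanent junction among $v_j,v_{j+1},\dots$. Hence $|\mathcal J_N|\to\infty$ on survival.

Let $\beta\to\infty$ and then $N\to\infty$ in (7). The right side tends to the survival probability. Since $\vartheta_T\le\mathbf 1_{\{T\text{ infinite}\}}$, the claimed convergence follows. ∎

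*Proof of Theorem B.* Assume $m\le3/2$. For the upper bound take $D=2$. By Lemma 4.1, Proposition 4.2 applies with $p$ equal to a constant times $(m-1)^4$. Then $\beta_0=O(p^{-4})=O((m-1)^{-16})$.

For the lower bound, link percolation is subcritical when $\beta\le1$, since $m(1-e^{-1})<1$. It remains to treat $\beta\in[1,h]$ for a suitable $h$.

The total size of a Poisson Galton–Watson tree has the Borel distribution. For $h\le(m-1)^{-2}$, Stirling's formula gives
$$
\mathbb P(|T|=h)=\frac{e^{-mh}(mh)^{h-1}}{h!}\ge c\,h^{-3/2}e^{-h(m-1-\log m)}\ge c'h^{-3/2}.
$$

By the many-to-one formula, the expectation of a sum over generation $k$ is $m^k$ times an expectation along a distinguished path. Each vertex of that path before generation $k$ independently has a Poisson$(m)$ number of additional children, with ordinary Galton–Watson subtrees.

Each eligible vertex of the path is therefore a reservoir independently, with probability $me^{-m}\mathbb P(|T|=h)$. For a universal $c_*>0$ and all large $k$, it follows that
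$$
\mathbb E\sum_{|x|=k}\exp\bigl(-c\,h^{-6}R_h(x)\bigr)\le m^k\exp\bigl(-c_*h^{-15/2}k\bigr),
$$
where $c$ is the constant of Theorem 5.1.

Choose $h=\lfloor c''(m-1)^{-2/15}\rfloor$, with $c''$ small and $m$ so close to one that $h\ge1$. The right side then tends to zero. By Fatou's lemma, the sum has lower limit zero for almost every tree.

This sum does not depend on $\beta$. Theorem 5.1 therefore gives $\vartheta_T(\beta,1)=0$ simultaneously for all $\beta\in[1,h]$. ∎

For Theorem C we use Schramm's method of doubling cycle lengths [14]. We give a version that starts from cycles of a fixed large length. A *random transposition* exchanges two independent uniform points of $\{1,\dots,n\}$, and does nothing if they coincide.

**Lemma 6.1.** *For $\rho,\varepsilon\in(0,1)$ there are $\delta>0$ and $A<\infty$ with the following property. For every power of two $K$ and all large $n$, there is an integer $s\le An/K$ such that the following holds. If a permutation has at least $\rho n$ points in cycles of length at least $K$, then after $s$ independent random transpositions it has, with probability at least $1-\varepsilon$, at least $\rho n/2$ points in cycles of length at least $\delta n$.*

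*Proof.* Let $g\ge1$ and $\delta\le\rho/8$, to be chosen below. Write $K=2^{j_0}$, and choose $j_1$ with $\delta n\le2^{j_1}<2\delta n$. For $j_0\le j<j_1$, phase $j$ consists of
$$
s_j=\lceil g_jn2^{-j}\rceil\ \text{ steps},\qquad g_j=g\bigl(1+\min\{j-j_0,j_1-j\}\bigr).
$$
The total number of steps is at most $8gn/K$.

Initially mark the points in cycles of length at least $K$. In phase $j$, a point loses its mark if a split puts it in a cycle shorter than $2^{j+1}$. It also loses its mark if its cycle is shorter than $2^{j+1}$ at the end of the phase. Stop if fewer than $\rho n/2$ marks remain. Throughout phase $j$, all marked points lie in cycles of length at least $2^j$.

A step splits off a cycle of a given length $\ell$ at most $2/n$ times in expectation. The first rule therefore removes at most $4^{j+1}/n$ marks per step in expectation. Over all phases this is at most
$$
8\sum_jg_j2^j\le48g\delta n .
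$$

For the second rule, consider a marked point whose cycle is shorter than $2^{j+1}$. Before stopping, at least $\rho n/4$ marked points lie outside that cycle. Each step merges it with one of their cycles with probability at least $\rho2^j/(2n)$. After such a merge its length is at least $2^{j+1}$, and only the first rule can remove the mark during this phase.

The probability that a given point loses its mark by the second rule in phase $j$ is thus at most $e^{-\rho g_j/2}$. The expected total number of lost marks is at most
$$
n\Bigl(48g\delta+\frac2{e^{\rho g/2}-1}\Bigr).
$$
Choose $g$ large and then $\delta$ small so that this is at most $\varepsilon\rho n/2$. Markov's inequality bounds the probability of stopping by $\varepsilon$. ∎

*Proof of Theorem C.* Take $D=2$. By Lemma 4.1, we can choose one $p>0$ for which Proposition 4.2 applies to all Poisson laws with mean in $[(1+m)/2,m]$. Let $N$ and $\beta_1=\beta_0$ be the corresponding constants, and put
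$$
\eta=\min\Bigl\{\frac p{3(N+1)},\frac{m-1}2\Bigr\}.
$$
Fix $\beta\ge\beta_1$ and $\varepsilon\in(0,1)$. Generate $G(n,m/n)$ by making each pair a regular edge with probability $(m-\eta)/n$ and a *spare* edge with probability $\eta/n$. With probability tending to one, at least $\kappa n$ spare edges carry exactly one link, where $\kappa=\eta\beta e^{-\beta}/4$.

Apply Lemma 6.1 with $p/4$ in place of $\rho$ and $e^{-2m-4}\varepsilon$ in place of $\varepsilon$. Choose $K$ so large that $s\le\kappa n$. Delete $s$ uniformly chosen spare edges with exactly one link.

*Long cycles before the edges are restored.* Pass to a subsequence along which $s/n$ converges. The remaining graph with its links converges locally in probability to a tree of the kind considered in Section 4. Its regular offspring law is Poisson with mean $m-\eta$, and the remaining spare edges are the irregular edges. A vertex has an irregular child with probability at most $\eta$.

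By Proposition 4.2 and (1), the root loop of this tree is infinite with probability at least $p/2$. Hence, for each fixed $R$, the fraction of vertices whose loop visits more than $R$ vertices is at least $p/2-o(1)$ in probability.

During $K$ periods, the $n$ trajectories starting at time zero traverse each link $2K$ times in total. With probability tending to one there are at most $m\beta n$ links. On that event, at most $2Km\beta n/R$ vertices lie in a cycle shorter than $K$ whose loop visits more than $R$ vertices.

Taking $R$ large, we conclude that with probability tending to one at least $pn/4$ vertices lie in cycles of length at least $K$.

*Restoring the edges.* Given the remaining configuration, the deleted edges are $s$ uniformly chosen distinct non-edges. Their links are at independent uniform times.

Suppose first that their endpoints were sampled independently and uniformly instead. Adding a link between two such points, at any time, multiplies the permutation by a conjugate of their transposition. The conjugating permutation does not depend on the two points, so this is again a random transposition. Lemma 6.1 therefore applies.

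The true law is this independent law conditioned on the sampled pairs being distinct non-edges with distinct endpoints. With probability tending to one, the remaining graph has at most $mn$ edges. Since $s\le n$, the conditioning event then has probability at least
$$
\Bigl(1-\frac{2m+3}n\Bigr)^n\ge e^{-2m-4}
$$
for large $n$.

The failure probability under the true law is thus at most $\varepsilon+o(1)$. This holds along every such subsequence, and proves the theorem with $\rho=p/8$. ∎
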